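\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\bF}{\mathbf F}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sW}{\mathsf W}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sd}{\mathsf d}
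\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\nord}[1]{\,{:}\,#1\,{:}\,}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\title[All-genus WDVV, sheaves, and elliptic genera]{All-genus WDVV recursion, one-dimensional sheaves, and elliptic genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a del Pezzo surface and $E$ an elliptic curve. We prove that, for every curve class of $S$, the all-genus Gromov--Witten series of $S\times E$ is an elliptic genus of the moduli space of stable one-dimensional sheaves on $S$. This is the del Pezzo analogue of the Igusa cusp form formula for $K3\times E$. It follows from a sheaves/Gromov--Witten correspondence for $\PP^1$-bundles over $S$, with arbitrary primary insertions and tangency conditions. The proof identifies an all-genus WDVV recursion with the leading term of a wall-crossing formula. As an application, the all-genus counts of curves through points in $\PP^3$ are expressed by integrals over moduli spaces of sheaves on $\PP^2$.
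\end{abstract}

\maketitle

\section{Introduction}

\subsection{Elliptic genera}
Let $S$ be a del Pezzo surface over $\C$ and $\beta$ a nonzero effective curve class. We write $k=k_\beta=-K_S\cdot\beta$, and $\pt\in H^4(S)$ for the point class. Let $E$ be an elliptic curve with point class $\omega$. For a divisor $D$ with $D\cdot\beta\neq0$, we consider the connected Gromov--Witten invariants
\[
N_{g,\beta,d}\coloneqq\frac1{D\cdot\beta}\int_{[\bM_{g,k}(S\times E,(\beta,d))]^{\vir}}ev_1^*(D\times\omega)\prod_{i=2}^k ev_i^*(\pt\times1).
\]
The first insertion fixes the translations of $E$, and we will see that the choice of $D$ does not matter. We keep $\beta$ fixed and sum over $g$ and $d$:
\[
F_\beta^{S\times E}\coloneqq\sum_{g,d\geq0}(-1)^gN_{g,\beta,d}\,z^{2g-2+k}q^d .
\]

Let $M_\beta$ be the moduli space of one-dimensional sheaves on $S$ with $c_1=\beta$ and $\chi=1$ which are stable with respect to $-K_S$. It is empty, or smooth and projective of dimension $\beta^2+1$, and it carries a universal sheaf $\FF$. For $\gamma\in H^*(S)$ and the projection $p:M_\beta\times S\to M_\beta$, put
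\[
\ch_j(\gamma)\coloneqq p_*(\ch_j(\FF)\gamma),\qquad H\coloneqq\ch_1(\pt).
\]
The class $H$ is pulled back from the hyperplane class of $|\beta|$. In terms of the Chern roots $x_i$ of $T_{M_\beta}$, the elliptic class is
\[
\Ell(M_\beta)\coloneqq\prod_i\frac{x_i\,\vartheta(x_i+z)}{\vartheta(x_i)},\qquad
\vartheta(x)\coloneqq2\sinh(x/2)\prod_{n\geq1}\frac{(1-q^ne^x)(1-q^ne^{-x})}{(1-q^n)^2}.
\]

\begin{thm}\label{thm:ell}
For every del Pezzo surface $S$ and every nonzero effective class $\beta$, we have
\[
F_\beta^{S\times E}=\frac1{\vartheta(z)}\int_{M_\beta}H^{k-1}\Ell(M_\beta).
\]
Moreover, $\int_{M_\beta}H^m\Ell(M_\beta)=0$ for all $m\geq k$.
\end{thm}

No primitivity or ampleness is required of $\beta$. The model for this statement is the Igusa cusp form formula for $K3\times E$, conjectured in \cite{OPa} and proven in \cite{OPi,OS}. Combined with the formula for the elliptic genera of Hilbert schemes \cite{DMVV,BL}, it says that the reduced connected series in a primitive class $\beta$ is $\pm\vartheta(z)^{-2}\int\Ell(M_\beta)$. In that case the equality is seen by computing both sides. Our proof compares the two sides without computing either of them.

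\begin{cor}\label{cor:jac}
Let $g_\beta=\frac12\beta\cdot(\beta+K_S)+1$. Then $\vartheta(z)^{2-k}F_\beta^{S\times E}$ is a weak Jacobi form of weight $0$ and index $g_\beta$. Its value at $z=0$ is
\[
N_{0,\beta,0}=\int_{M_\beta}H^{k-1}c_{2g_\beta}(T_{M_\beta}).
\]
\end{cor}

Here $N_{0,\beta,0}$ is the genus $0$ Gromov--Witten invariant of $S$. Since $c_1(M_\beta)=kH$, Kontsevich's counts of rational plane curves are thus normalized Chern numbers of moduli spaces of sheaves. The coefficient of $q^0$ in the Jacobi form is the BPS polynomial of \cite{AB}.

\subsection{Sheaves/GW correspondence}
Theorem \ref{thm:ell} is the trace of a more precise statement. Let $L$ be a line bundle on $S$ and $Y=\PP(\cO\oplus L)$. Let $S_0,S_\infty\subset Y$ be the sections with normal bundles $L$ and $L^{-1}$. Fix integers $a_1,\dots,a_n$ with $\sum a_i=L\cdot\beta$. We consider rubber maps to $Y$ in which the $i$-th marking has contact order $|a_i|$ with $S_0$ if $a_i>0$, has contact order $|a_i|$ with $S_\infty$ if $a_i<0$, and is interior if $a_i=0$. Their virtual class pushes forward to the double ramification cycle $\DR_{g,a,\beta}(S,L)$ on $\bM_{g,n}(S,\beta)$, of dimension $k-1+n$ \cite{JPPZ}. For classes $\gamma_i\in H^{2\deg\gamma_i}(S)$, put
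\begin{align*}
\langle(a_1,\gamma_1),\dots,(a_n,\gamma_n)\rangle_{g,\beta}&\coloneqq\int_{\DR_{g,a,\beta}(S,L)}\prod_{i=1}^nev_i^*(\gamma_i),\\
F_\beta(a;\gamma)&\coloneqq\sum_{g\geq0}(-1)^g\langle(a_1,\gamma_1),\dots,(a_n,\gamma_n)\rangle_{g,\beta}\,z^{2g-2+k}.
\end{align*}
These vanish unless $\sum(\deg\gamma_i-1)=k-1$. On the sheaf side, put
\[
\cS(z)\coloneqq\frac{\sinh(z/2)}{z/2},\qquad
X(M_\beta)\coloneqq\Ell(M_\beta)|_{q=0},\qquad
\tau_a(\gamma)\coloneqq\sum_{j\geq1}(-a)^{j-1}\ch_j(\gamma).
\]
So $X$ is the symmetrized class of the $\chi_y$-genus. We define
\[
I_\beta(a;\gamma)\coloneqq\frac{\prod_i\cS(a_iz)}{2\sinh(z/2)}\int_{M_\beta}X(M_\beta)\,e^{\ch_2(L)}\prod_{i=1}^n\tau_{a_i}(\gamma_i).
\]
The condition $\sum a_i=L\cdot\beta$ makes the integrand independent of the choice of $\FF$.

\begin{thm}\label{thm:corr}
Let $S$ be a del Pezzo surface and $L$ a line bundle on $S$. If $K_S^2=1$, assume that $L$ is trivial. Then for all $\beta$, $a$ and $\gamma$:
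\begin{enumerate}
\item $F_\beta(a;\gamma)=I_\beta(a;\gamma)$ if $\sum(\deg\gamma_i-1)=k-1$;
\item $I_\beta(a;\gamma)=0$ if $\sum(\deg\gamma_i-1)>k-1$.
\end{enumerate}
\end{thm}

\begin{rmk}
We prove both theorems with $M_\beta$ replaced by any of the fine moduli spaces $M^B_\beta$ of Section \ref{subsec:stab}. So these integrals depend neither on the polarization nor on the Euler characteristic of the sheaves. We do not treat nontrivial $L$ when $K_S^2=1$.
\end{rmk}

\subsection{All-genus recursion}\label{subsec:rec}
Both sides of Theorem \ref{thm:corr} are governed by a recursion whose unknowns are operators. Let $\cF$ be the Fock space generated from a vacuum $|0\rangle$ by the operators $\alpha_a(\gamma)$, for $a\in\Z\setminus\{0\}$ and $\gamma\in H^*(S)$, with
\[
[\alpha_a(\gamma),\alpha_b(\gamma')]=a\,\delta_{a+b,0}\int_S\gamma\gamma',\qquad\alpha_a(\gamma)|0\rangle=0\quad\text{for }a>0.
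\]
Fix dual homogeneous bases $(\eta_j)$ and $(\eta^j)$ of $H^*(S)$, and put $z=\sqrt{-1}\,h$. We define
\begin{align}
\sd_\gamma&\coloneqq\sum_{a>0}\sum_j\alpha_{-a}(\gamma\eta_j)\alpha_a(\eta^j),\notag\\
\sE_\beta&\coloneqq\sum_{g,n}\frac{h^{2g-2+n}}{n!}\sum_{a,j}\langle(a_1,\eta_{j_1}),\dots,(a_n,\eta_{j_n})\rangle_{g,\beta}\nord{\alpha_{a_1}(\eta^{j_1})\cdots\alpha_{a_n}(\eta^{j_n})}.\label{eq:E}
\end{align}
Here the $a_i$ are nonzero with sum $L\cdot\beta$, and the normal ordering puts the $\alpha_a$ with $a>0$ on the right. We write $\sE_\beta(\gamma_1,\dots,\gamma_m)$ for the same sum with the additional insertions $(0,\gamma_1),\dots,(0,\gamma_m)$ in the bracket.

\begin{thm}\label{thm:rec}
For every divisor $D$ with $D\cdot\beta=D\cdot L=0$, we have
\begin{equation}\label{eq:rec}
[\sd_D,\sE_\beta]=-\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_1,\beta_2>0}}(D\cdot\beta_1)\,\sE_{\beta_1}\sE_{\beta_2}.
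\end{equation}
If $K_S^2\leq6$, these equations determine all the $\sE_\beta$ from those with $k_\beta=1$.
\end{thm}

On the sheaf side, we attach an operator on $\cF$ to each moduli stack of semistable sheaves, by integrating a vertex operator. These operators satisfy a wall-crossing formula. Tensoring with $\cO(D)$ translates the stability condition, and the leading term of the resulting wall-crossing identity is exactly \eqref{eq:rec}.

\subsection{Fano threefolds}
For $\gamma$ of positive degree, put
\begin{equation}\label{eq:G}
\sG_\gamma\coloneqq\sd_\gamma+\sum_{\beta>0}Q^\beta\sE_\beta(\gamma).
\end{equation}
By Theorem \ref{thm:corr}, the coefficients of $\sG_\gamma$ are explicit integrals over the spaces $M_\beta$. We use $\langle\cdots\rangle^\bullet$ for Gromov--Witten invariants with possibly disconnected domain and no contracted connected component.

\begin{cor}\label{cor:fano}
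\begin{enumerate}
\item Take $S=\PP^2$, $L=\cO(1)$ and $Q=1$. Then
\[
\sum_gh^{2g-2}\langle\pt^{2d}\rangle^{\bullet,\PP^3}_{g,d}=\frac{h^{-d}}{d!}\,\langle0|\,\sG_\pt^{2d}\,\alpha_{-1}(1)^d\,|0\rangle.
\]
\item Take any del Pezzo surface $S$ and $L=\cO$. For $\gamma_i$ of positive degree,
\[
\sum_{g,\beta}h^{2g-2}Q^\beta\Big\langle\prod_{i=1}^n(\gamma_i\times\pt)\Big\rangle^{\bullet,S\times\PP^1}_{g,(\beta,d)}=\frac{h^{-2d}}{(d!)^2}\,\langle0|\,\alpha_1(1)^d\,\sG_{\gamma_1}\cdots\sG_{\gamma_n}\,\alpha_{-1}(1)^d\,|0\rangle.
\]
\end{enumerate}
\end{cor}

\subsection{Earlier work}
Bousseau and Wu \cite{BW} proved an all-genus WDVV recursion for the local threefolds $\cO_X(-D)$ with $D$ rational and ample, and expressed the BPS invariants by Betti numbers of quiver moduli. They asked for all-genus recursions for other Fano threefolds. Our results give both a recursion and a moduli interpretation for compact threefolds. Unlike theirs, our recursion is for operators, and we do not claim that it closes on the scalar series.

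Bousseau \cite{Bou} related the $\lambda_g$-invariants of $\PP^2$ relative to a smooth cubic to the Betti numbers of $M_\beta$. The link between refined curve counts and $\chi_y$-genera goes back to G\"ottsche and Shende \cite{GS}. These works are closest to the case $L=\cO$, $a=0$ of Theorem \ref{thm:corr}, where $\DR$ reduces to $(-1)^g\lambda_g$. Bae, Molcho and Pixton \cite{BMP} relate the double ramification formula to pushforwards from compactified Jacobians of stable curves. The curves in $|\beta|$, in contrast, have arbitrary singularities and can be nonreduced.

Several of our tools are known. For trivial $L$, equation \eqref{eq:rec} is an instance of the commutativity of the quantum double ramification Hamiltonians of Buryak and Rossi \cite{BR}. Vertex algebras were introduced into wall-crossing by Joyce \cite{J}, and Karpov and Moreira \cite{KM} derive $K$-theoretic wall-crossing from non-abelian localization, as we do. Traces of vertex operators on $\cF$ appear in \cite{CO}. Corollary \ref{cor:fano} is a threefold analogue of the Fock space formula for Severi degrees in \cite{CP}.

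\subsection{Organization of the paper}
Section \ref{sec:GW} treats the Gromov--Witten side and proves Theorem \ref{thm:rec}. Section \ref{sec:sh} derives the same recursion on the sheaf side. We prove Theorem \ref{thm:corr} in Section \ref{sec:corr}, and Theorem \ref{thm:ell} and the two corollaries in Section \ref{sec:app}. Section \ref{sec:num} contains numerical examples.

\section{All-genus WDVV recursion}\label{sec:GW}

\subsection{Fock space}
The space $\cF$ has two gradings. The operator $\alpha_a(\gamma)$ has \emph{energy} $-a$ and \emph{degree} $\deg\gamma-1$. The subspace $\cF_n$ of energy $n$ is finite dimensional. Every operator of fixed energy has a unique expansion in normally ordered monomials, and its component of degree $j$ is the sum of the monomials of degree $j$. By the dimension constraint, $\sE_\beta$ has energy $-L\cdot\beta$ and degree $1-k$. For a divisor $D$, the operator $\sd_D$ has degree $1$, and
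\begin{equation}\label{eq:dD}
[\sd_D,\alpha_a(\gamma)]=-a\,\alpha_a(D\gamma).
\end{equation}

\begin{lem}\label{lem:lef}
If $D^2\neq0$, then a map $\cF_n\to\cF_{n'}$ of negative degree which commutes with $\sd_D$ is zero. If $K_S^2\leq6$, then for all $\beta$ and $L$ there is a divisor $D$ with $D\cdot\beta=D\cdot L=0$ and $D^2\neq0$.
\end{lem}

\begin{proof}
Since $D^2\neq0$, multiplication by $aD$ on $H^*(S)$ is the raising operator of an $\mathfrak{sl}_2$-action with weights $2(\deg-1)$. By \eqref{eq:dD}, $\sd_D$ is then the raising operator of an $\mathfrak{sl}_2$-action on each $\cF_n$, whose weight is twice the degree. In the finite dimensional representation $\Hom(\cF_n,\cF_{n'})$, the raising operator is injective in negative weights.

If $K_S^2\leq6$, the orthogonal complement of $\beta$ and $L$ in $\operatorname{Pic}(S)$ has rank at least $2$. By the Hodge index theorem, it is not totally isotropic.
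\end{proof}

\subsection{Proof of Theorem \ref{thm:rec}}\label{subsec:tube}
Let $\Gamma$ be a list of classes in $H^*(Y)$. The disconnected invariants of $Y$ relative to $S_0\cup S_\infty$, with interior insertions $\Gamma$ and no contracted connected component, are the matrix elements of an operator $\sZ(\Gamma)$ on $\cF$. Its input is the relative condition along $S_0$. A connected component of genus $g$ with $\ell$ relative markings, lying over the class $\beta$, has weight $h^{2g-2+\ell}Q^\beta$. Equivalently, $\sZ(\Gamma)$ is obtained by forming the connected series as in \eqref{eq:E} and multiplying them in normal order. The totally ramified rational covers of fibers without interior markings account for the identity operator. Under the degeneration of $Y$ to $Y\cup Y$, the degeneration formula \cite{Li} becomes composition of operators.

Let $\xi\in H^4(Y)$ be the pullback of $\pt$, and let $\sZ(e^{s\xi})=\sum_m\sZ(\xi,\dots,\xi)s^m/m!$, with $m$ insertions in the $m$-th term. The degeneration formula gives $\sZ(e^{s\xi})^2=\sZ(e^{s\xi})$. At $Q=s=0$ this operator is $1+O(h)$, so it is invertible. Hence
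\begin{equation}\label{eq:tube}
\sZ(e^{s\xi})=1 .
\end{equation}
In other words, all connected invariants whose interior insertions are copies of $\xi$ vanish, except for the fiber covers above.

The rigidification lemma \cite[Lemma 2]{MP} says that the virtual class of $(Y,S_0\cup S_\infty)$, capped with $[S_0]$ or with $[S_\infty]$ at an interior marking, pushes forward to the rubber virtual class. With \eqref{eq:tube}, this shows that for $\beta\neq0$
\begin{equation}\label{eq:rigid}
[Q^\beta]\,\sZ(\gamma S_0,\xi,\dots,\xi)=[Q^\beta]\,\sZ(\gamma S_\infty,\xi,\dots,\xi)=\sE_\beta(\gamma,\pt,\dots,\pt).
\end{equation}
For $\beta=0$ all the evaluation maps to $S$ agree. If there is a single interior marking, the integrand is then pulled back under forgetting it, unless the genus is $0$ and there are two relative markings. This last case contributes $\sd_\gamma$. So $\sZ(\gamma S_0)=\sZ(\gamma S_\infty)=\sG_\gamma$. The divisor equation gives $\sE_\beta(D,\dots)=(D\cdot\beta)\sE_\beta(\dots)$.

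Now let $D'=-K_S$. By the degeneration formula,
\[
\sZ(D'S_0,DS_\infty)=\sG_D\sG_{D'},\qquad\sZ(DS_0,D'S_\infty)=\sG_{D'}\sG_D .
\]
Since $S_0-S_\infty=L$ and $D\cdot L=0$, we have $DS_0=DS_\infty$ and $D'S_0=D'S_\infty+(D'\cdot L)\xi$. Therefore
\[
[\sG_D,\sG_{D'}]=(D'\cdot L)\,\sZ(DS_0,\xi).
\]
The coefficient of $Q^\beta$ on the right vanishes by \eqref{eq:rigid}, because $D\cdot\beta=0$. On the left it is
\[
k\,[\sd_D,\sE_\beta]+\sum_{\beta_1+\beta_2=\beta}\big((D\cdot\beta_1)k_{\beta_2}-k_{\beta_1}(D\cdot\beta_2)\big)\sE_{\beta_1}\sE_{\beta_2},
\]
and the coefficient in the sum equals $k(D\cdot\beta_1)$. This proves \eqref{eq:rec}. For $k\geq2$ the operator $\sE_\beta$ has negative degree, so the last claim follows from Lemma \ref{lem:lef}. \qed

\subsection{Exceptional curves}
We recall three facts about double ramification cycles.
\begin{enumerate}
\item[(a)] On the Picard stack of genus $g$ curves there is an explicit tautological class $\mathsf P=\sum_c\mathsf P^c$, given by Pixton's graph sum. It satisfies $\mathsf P^c=0$ for $c>g$, and $\DR_{g,a,\beta}(S,L)$ is obtained by applying $\mathsf P^g$, for the pullback of $L$, to $[\bM_{g,n}(S,\beta)]^\vir$ \cite{JPPZ,BHPSS}.
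\item[(b)] For fixed $g,\beta,\gamma$, the bracket $\langle(a_1,\gamma_1),\dots,(a_n,\gamma_n)\rangle_{g,\beta}$ is a polynomial on the hyperplane $\sum a_i=L\cdot\beta$. Indeed, by \cite[Theorem 4.1]{Sp}, the constant terms of the sums over weightings in Pixton's formula are polynomial in the charges of the vertices. This polynomiality was first proven by Pixton and Zagier.
\item[(c)] For the ordinary double ramification cycle on $\bM_{g,n+1}$, we have \cite[Theorem 1]{BSSZ}
\[
\int_{\DR_g(a_0,a_1,\dots,a_n)}\psi_0^{2g-2+n}=[z^{2g}]\,\frac{\prod_{i=1}^n\cS(a_iz)}{\cS(z)}.
\]
\end{enumerate}

\begin{lem}\label{lem:exc}
Let $e\subset S$ be a $(-1)$-curve. For every $L$, if $\sum(\deg\gamma_i-1)=0$, then
\[
F_e(a;\gamma)=\frac{1}{2\sinh(z/2)}\prod_{i=1}^n\Big(\cS(a_iz)\int_e\gamma_i\Big).
\]
\end{lem}

\begin{proof}
Both sides vanish if some $\gamma_i$ is a point class. Otherwise all the $\gamma_i$ are divisors, and by the divisor equation we can assume $n\geq2$. We have $\bM_{g,n}(S,e)=\bM_{g,n}(\PP^1,1)$, with obstruction bundle $H^1(C,f^*\cO(-1))$. We localize with respect to the $\C^*$-action with tangent weight $t$ at $0\in\PP^1$. We lift $\gamma_i|_e$ to $(\int_e\gamma_i)[0]$, give $\cO(-1)$ the weights $-t$ at $0$ and $0$ at $\infty$, and linearize $L|_e$ arbitrarily. The fixed loci which contribute are $\bM_{g_1,n+1}\times\bM_{g_2,1}$, with all the markings over $0$.

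The weight of a separating edge in Pixton's sum is forced. So the restriction of $\mathsf P$ to such a locus is the product of the classes $\mathsf P$ of the three parts of the curve. By the vanishing in (a), $\mathsf P^g$ restricts to $\DR_{g_1}(-L\cdot e,a_1,\dots,a_n)\times\DR_{g_2}(0)$. The second factor is $(-1)^{g_2}\lambda_{g_2}$, and the obstruction bundle supplies another factor $\lambda_{g_2}$. Since $\lambda_{g_2}^2=0$ for $g_2>0$, only $g_2=0$ contributes. By Mumford's relation, the Hodge classes over $0$ multiply to $(-1)^gt^{2g}$. The invariant is therefore
\[
\prod_i\Big(\int_e\gamma_i\Big)\int_{\DR_g(-L\cdot e,a_1,\dots,a_n)}\frac{(-1)^gt^{2g+n-1}}{t-\psi_0},
\]
and we conclude by (c).
\end{proof}

\subsection{Blow-ups}
Let $\pi:S\to S'$ be the contraction of a $(-1)$-curve $e$. Assume that $\beta=\pi^*\beta'$ and $L=\pi^*L'$.

\begin{lem}\label{lem:GWbl}
We have $F_\beta(a;\gamma_1,\dots,\gamma_n)=F_{\beta'}(a;\pi_*\gamma_1,\dots,\pi_*\gamma_n)$.
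\end{lem}

\begin{proof}
We can assume that each $\gamma_i$ is either pulled back from $S'$ or equal to $e$, and that $\sum(\deg\gamma_i-1)=k-1$. After rigidification, both sides are relative invariants of $\PP^1$-bundles with one more insertion $DS_0$, where $D$ is pulled back from $S'$. By \cite{TY}, they are the constant terms in $r\gg0$ of the corresponding absolute invariants of the $r$-th root stacks along $S_0\cup S_\infty$. It suffices to compare these orbifold invariants.

Degenerate $S'$ to $S\cup_e\PP^2$, by deformation to the normal cone of the point $\pi(e)$. Blowing up the strict transform of $\pi(e)\times\mathbb A^1$ gives a degeneration of $S$ to $S\cup_e\operatorname{Bl}_\pt\PP^2$. We pull back the root stack to both families and apply the orbifold degeneration formula \cite{AF}. The two special fibers have the same first component. Classes of positive degree pulled back from $S'$ vanish on the second component, and the class $e$ of the general fiber vanishes on the first one.

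Consider a term of the degeneration formula. Its part in the first component lies over a class $\pi^*\beta'-me$, and has $\ell\leq m$ contact points and $n_1$ other markings. The first Chern class of this component is $-K_S+(S_0+S_\infty)/r$. It is a threefold and the ages are nonnegative, so the virtual dimension is at most
\[
(k-m)+C/r+n_1+\ell-m\leq k+n_1-m+C/r,
\]
with $C$ independent of $r$. On the other hand, the sum of $\deg-1$ over all the insertions, including $DS_0$, is $k$, and the insertions on the second component have degree at most $1$. So the insertions on the first component have total degree at least $k+n_1$. For $r>C$ this forces $m=0$.

The connected curve then lies entirely in the first component. Hence invariants with an insertion $e$ vanish, and the other invariants of $S$ and $S'$ are equal to the same relative invariant of the first component.
\end{proof}

\section{One-dimensional sheaves}\label{sec:sh}

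\subsection{Stability}\label{subsec:stab}
For $B\in\operatorname{Pic}(S)_\Q$ and a sheaf $F$ of dimension at most one, put
\[
\theta_B(F)=\chi(F)+B\cdot c_1(F).
\]
We call $F$ \emph{$B$-semistable} if $\theta_B(F)=0$ and $\theta_B(F')\leq0$ for all $F'\subset F$. It is \emph{$B$-stable} if the inequality is strict for $0\neq F'\neq F$. Such sheaves are pure. For $B\cdot\beta\in\Z$, let $\fM^B_\beta$ be the stack of $B$-semistable sheaves with $c_1=\beta$.

A sheaf $F$ is $(B+D)$-semistable if and only if $F(D)$ is $B$-semistable. After such a twist we can assume that $-B$ is ample, and $B$-semistability is then Gieseker semistability for $-B$. So $\fM_\beta^B$ is a quotient stack of finite type with a projective good moduli space \cite[Chapter 4]{HuL}.

For $B$-semistable sheaves $F$ and $F'$, we have
\begin{equation}\label{eq:ext2}
\Ext^2(F,F')=\Hom(F',F\otimes K_S)^\vee=0 .
\end{equation}
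Indeed, the image $G$ of a nonzero map would satisfy both $\theta_B(G)\geq0$ and $\theta_B(G)-K_S\cdot c_1(G)\leq0$. Thus $\fM^B_\beta$ is smooth of dimension $\beta^2$.

We call $B$ \emph{generic} for $\beta$ if the vector $(\beta,B\cdot\beta)$ is integral and primitive, and every point of $\fM^B_\beta$ is stable. Then $\fM^B_\beta=M^B_\beta\times B\mathbb G_m$, where $M_\beta^B$ is a smooth projective fine moduli space \cite[Theorem 4.6.5]{HuL}. The choice $B=K_S/k$ gives $M_\beta$. We write $I^B_\beta(a;\gamma)$ for the integral $I_\beta(a;\gamma)$ taken over $M_\beta^B$.

The next lemma is a simple case of the wall-crossing on a blow-up studied in \cite{NY}. We keep the notation of Lemma \ref{lem:GWbl}.

\begin{lem}\label{lem:shbl}
Let $B'$ be generic for $\beta'$, and $B=\pi^*B'+\epsilon e$ with $0<\epsilon\ll1$ rational. Then $B$ is generic for $\beta$, and $\pi^*$ induces an isomorphism $M^{B'}_{\beta'}\simeq M^B_\beta$. In particular, $I^B_\beta(a;\gamma)=I^{B'}_{\beta'}(a;\pi_*\gamma)$.
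\end{lem}

\begin{proof}
A pure one-dimensional sheaf $G$ on $S'$ has a two-term locally free resolution. So $\mathbf L\pi^*G=\pi^*G$ is pure, and $\theta_B(\pi^*G)=\theta_{B'}(G)$.

Let $F$ be $B$-semistable of class $\beta$. Since $\theta_B(\cO_e(-1))=-\epsilon$ and $\theta_B(\cO_e)=1-\epsilon$, we have
\[
\Hom(F,\cO_e(-1))=0,\qquad\Ext^2(F,\cO_e(-1))=\Hom(\cO_e,F)^\vee=0 .
\]
As $\chi(F,\cO_e(-1))=-\beta\cdot e=0$, we get $\mathbf R\Hom(F,\cO_e(-1))=0$. By the blow-up formula for derived categories, $F=\mathbf L\pi^*F'$ with $F'=\mathbf R\pi_*F$. Since $\pi^*R^1\pi_*F=\mathcal H^1(\mathbf L\pi^*F')=0$, the complex $F'$ is a sheaf. It is pure because $F$ is pure and $\Hom(\cO_e,F)=0$. Pulling back saturated subsheaves shows that $F'$ is $B'$-semistable, hence stable.

Conversely, let $F'$ be $B'$-stable and $0\neq G\subsetneq\pi^*F'$. Then $\pi_*G\subsetneq F'$ and $\theta_{\pi^*B'}(G)\leq\theta_{B'}(\pi_*G)$. If $\pi_*G\neq0$, the last number is negative. It lies in a fixed discrete set, and $c_1(G)$ lies in a fixed finite set, so $\theta_B(G)<0$ for small $\epsilon$. If $\pi_*G=0$, then $c_1(G)=me$ with $m>0$, and $\theta_B(G)\leq-m\epsilon$. So $\pi^*F'$ is $B$-stable.

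Since $\mathbf L\pi^*$ is fully faithful, we obtain an isomorphism of moduli spaces, under which the universal sheaf pulls back. The last claim is the projection formula.
\end{proof}

\subsection{Vertex operators}
We work over the field $\C((y^{1/2}))$. Rational functions of $y^{1/2}$ will be expanded in $z$ by setting $y^{1/2}=e^{-z/2}$. Put
\[
\sigma_m=\sqrt{-1}\,(y^{m/2}-y^{-m/2}),\qquad\text{so that}\qquad\sigma_m^2=2-y^m-y^{-m},\qquad\frac{\sigma_m}{m}=h\,\cS(mz).
\]
For $m\in\Z\setminus\{0\}$, let $\psi^m$ be the Adams operation in $K$-theory, where $\psi^{-1}$ is the duality. We also let $\psi^m$ act on $H^{2j}(S)$ by $m^j$. Define $u_m\in1+H^{>0}(S)$ by
\[
\sigma_m^2u_m=\psi^m(\td_S)\big((1-y^m)e^{mK_S}+1-y^{-m}\big).
\]

Let $F$ be a family of sheaves on $S$ over a smooth quotient stack $\mathfrak X$. Since $S$ has a full exceptional collection, we can write uniquely $[F]=\sum_iF_i\boxtimes\kappa_i$, where $(\kappa_i)$ is a fixed basis of $K(S)$ and $F_i\in K^0(\mathfrak X)$. Put
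\[
\bF_m=\frac1m\sum_i\psi^m(F_i)\otimes\psi^m(\ch\kappa_i)\in K^0(\mathfrak X)\otimes H^*(S).
\]
The \emph{vertex operator} of $F$ is
\[
V(F)=\exp\Big(\sum_{m>0}\frac{\sigma_m}m\alpha_{-m}(\bF_m)\Big)\exp\Big(\sum_{m>0}\frac{\sigma_m}m\alpha_m(u_m\bF_{-m})\Big).
\]
Its matrix elements lie in $K^0(\mathfrak X)\otimes\C(y^{1/2})$.

For two families $F,F'$, let $\cX(F,F')=\mathbf Rp_*\mathbf R\mathcal Hom(F,F')\in K^0(\mathfrak X)$. For $A\in K(S)$, Riemann--Roch on $S$ gives
\[
\int_S\bF_{-m}\bF'_m\,\psi^m(\ch(A)\td_S)=-\psi^m\cX(F,F'\otimes A).
\]
By Serre duality, $\cX(F,F'\otimes K_S)=\cX(F',F)^\vee$. Hence
\begin{equation}\label{eq:kernel}
\cK_m(F,F')\coloneqq\sigma_m^2\int_Su_m\bF_{-m}\bF'_m=-(1-y^m)\psi^m\cX(F',F)^\vee-(1-y^{-m})\psi^m\cX(F,F').
\end{equation}
The commutation relations give
\begin{equation}\label{eq:ope}
V(F)V(F')=\exp\Big(\sum_{m>0}\frac{\cK_m(F,F')}m\Big)V(F\oplus F'),
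\end{equation}
as formal series graded by the weights of the scalings of $F$ and $F'$.

Let $\kappa_L\in K(S)$ be the class with rank $0$, $c_1=L$ and $\chi=0$, so that $\ch(\kappa_L)\td_S=L$. The line bundle $\lambda(F)=\det\mathbf Rp_*(F\otimes\kappa_L)$ is multiplicative in $F$, and has first Chern class $\ch_2(L)$. Let $\FF$ be the universal sheaf on $\fM^B_\beta$ and $\TT=-\cX(\FF,\FF)$ the class of the tangent complex. We define an operator on $\cF$ by
\[
\delta^B_\beta\coloneqq y^{-\beta^2/2}\,\chi\big(\fM^B_\beta,\ \Lambda_{-y}(\TT^\vee)\otimes\lambda(\FF)\otimes V(\FF)\big).
\]
Each coefficient in $y$ of each matrix element is finite, because the good moduli space is proper. Scalar automorphisms act on $\lambda(\FF)$ with weight $L\cdot\beta$, and on $\bF_m$ with weight $m$. So $\delta^B_\beta$ has energy $-L\cdot\beta$.

Replacing $F$ by $F(D)$ multiplies $\bF_m$ by $e^{mD}$. By \eqref{eq:dD}, it conjugates $V(F)$ by $e^{\sd_D}$. If $D\cdot L=0$, then $\kappa_L(D)=\kappa_L$, so $\lambda$ does not change. Therefore
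\begin{equation}\label{eq:twist}
\delta^{B+D}_\beta=e^{-\ad\sd_D}\,\delta^B_\beta\qquad\text{if }D\cdot L=0 .
\end{equation}

\begin{lem}\label{lem:fine}
Let $B$ be generic for $\beta$. Then $\delta_\beta^B$ has coefficients in $\C(y^{1/2})$, and it is obtained from
\begin{equation}\label{eq:delta0}
\sum_n\frac{h^n}{n!}\sum_{a,j}I^B_\beta(a;\eta_{j_1},\dots,\eta_{j_n})\nord{\alpha_{a_1}(\eta^{j_1})\cdots\alpha_{a_n}(\eta^{j_n})}
\end{equation}
by the substitution $\alpha_m(\gamma)\mapsto\alpha_m(u_m\gamma)$ for $m>0$. In particular, if one of these two operators has no component of degree $<j$, then the same holds for the other, and their components of degree $j$ agree.
\end{lem}

\begin{proof}
We have $\TT=T_M-\cO$ for $M=M^B_\beta$, and the Euler characteristic on $B\mathbb G_m$ imposes $\sum a_i=L\cdot\beta$. Now apply Riemann--Roch on $M$, using
\[
\frac{y^{-\beta^2/2}}{1-y}\ch(\Lambda_{-y}T_M^\vee)\td_M=\frac{X(M)}{2\sinh(z/2)},\qquad\ch(\bF_{-a})=\sum_j\tau_a(\eta_j)\eta^j .
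\]
The last claim holds because the substitution is the identity plus terms which raise the degree.
\end{proof}

\subsection{Wall-crossing}

\begin{prop}\label{prop:wc}
Let $B_0\cdot\beta\in\Z$, and let $B$ be rational and close enough to $B_0$. For an effective class $\beta_i$, put $t_i=(B-B_0)\cdot\beta_i/k_{\beta_i}$ and $B_i=B+t_iK_S$. Then
\[
\delta^{B_0}_\beta=\sum\delta^{B_1}_{\beta_1}\cdots\delta^{B_r}_{\beta_r},
\]
where the sum is over the decompositions $\beta=\beta_1+\dots+\beta_r$ into nonzero effective classes with $B_0\cdot\beta_i\in\Z$ and $t_1>\dots>t_r$.
\end{prop}

\begin{proof}
Consider the slope $\mu(F)=\theta_B(F)/k_{c_1(F)}$. A sheaf is $\mu$-semistable of slope $t$ if and only if it is $(B+tK_S)$-semistable. There are finitely many effective classes $\beta'$ with $k_{\beta'}\leq k$, and $\theta_{B_0}$ has discrete image. So for $B$ close to $B_0$, a sheaf of class $\beta$ is $B_0$-semistable if and only if all its Harder--Narasimhan factors for $\mu$ satisfy $\theta_{B_0}=0$, and these factors are then $B_0$-semistable.

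Thus the smooth stack $\fM^{B_0}_\beta$ has a Harder--Narasimhan $\Theta$-stratification, indexed by the decompositions in the statement, with centers $\mathfrak Z=\prod_i\fM^{B_i}_{\beta_i}$. On $\mathfrak Z$ we have $\FF=\bigoplus\FF_i$ and $\TT=\TT_{\mathfrak Z}+N^++N^-$, where
\[
N^+=-\sum_{i<j}\cX(\FF_j,\FF_i),\qquad N^-=-\sum_{i<j}\cX(\FF_i,\FF_j).
\]
Here $N^+$ is tangent to the stratum and $N^-$ is normal to it. For $i<j$ we have $\Hom(F_i,F_j)=0$ by the order of the slopes, and $\Ext^2(F_i,F_j)=0$ by \eqref{eq:ext2}. So $N^-$ is a vector bundle of rank $\sum_{i<j}\beta_i\cdot\beta_j$.

The non-abelian localization theorem (\cite{TW}, \cite[Theorem 5.1]{HL}) states that for every perfect complex $G$,
\[
\chi(\fM^{B_0}_\beta,G)=\sum_{\mathfrak Z}(-1)^{\rk N^-}\chi\big(\mathfrak Z,\ G\otimes\det N^-\otimes\Sym N^-\otimes\Sym(N^+)^\vee\big).
\]
Only finitely many symmetric powers contribute, for weight reasons. We apply this to each coefficient of $\Lambda_{-y}(\TT^\vee)\otimes\lambda(\FF)\otimes V(\FF)$. Since $N^-$ is a vector bundle,
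\[
(-1)^{\rk N^-}\det N^-\otimes\Lambda_{-y}(N^-)^\vee=y^{\rk N^-}\Lambda_{-1/y}N^-.
\]
We also have $\Lambda_{-t}W=\exp(-\sum t^m\psi^mW/m)$ and $\Sym W=\exp(\sum\psi^mW/m)$. So the product of all the factors involving $N^\pm$ is
\[
y^{\rk N^-}\exp\sum_{m>0}\frac{(1-y^m)\psi^m(N^+)^\vee+(1-y^{-m})\psi^mN^-}m
=y^{\rk N^-}\exp\sum_{i<j}\sum_{m>0}\frac{\cK_m(\FF_i,\FF_j)}m,
\]
by \eqref{eq:kernel}. By \eqref{eq:ope}, the exponential turns $V(\bigoplus\FF_i)$ into $V(\FF_1)\cdots V(\FF_r)$. The power of $y$ turns $y^{-\beta^2/2}$ into $\prod y^{-\beta_i^2/2}$. By the K\"unneth formula, $\mathfrak Z$ contributes $\delta^{B_1}_{\beta_1}\cdots\delta^{B_r}_{\beta_r}$.
\end{proof}

\subsection{Leading terms}
By adjunction and the Hodge index theorem, an effective class with $k=1$ is a $(-1)$-curve, or is $-K_S$ with $K_S^2=1$. For such a class, every $B$ with $B\cdot\beta\in\Z$ is generic, and $M^B_\beta$ depends only on $B\cdot\beta$. For a $(-1)$-curve $e$, the space $M_e^B$ is a point. There $\tau_a(\pt)=0$, and $\tau_a(D)=D\cdot e$ for a divisor $D$. So Lemma \ref{lem:exc} gives
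\begin{equation}\label{eq:base}
I^B_e(a;\gamma)=F_e(a;\gamma)\qquad\text{if }\textstyle\sum(\deg\gamma_i-1)=0 .
\end{equation}

\begin{prop}\label{prop:lead}
Assume that $K_S^2\leq6$, and that $L$ is trivial if $K_S^2=1$. Let $B\cdot\beta\in\Z$.
\begin{enumerate}
\item The operator $\delta_\beta^B$ has no component of degree $<1-k$.
\item Its component $\sW_\beta$ of degree $1-k$ does not depend on $B$, and has coefficients in $\C(y^{1/2})$.
\item For every divisor $D$ with $D\cdot\beta=D\cdot L=0$ and $D^2\neq0$,
\begin{equation}\label{eq:recW}
[\sd_D,\sW_\beta]=\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_1,\beta_2>0}}(D\cdot\beta_1)\,\sW_{\beta_1}\sW_{\beta_2}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $k$. Take $D$ as in (3), which exists by Lemma \ref{lem:lef}, and put $B_t=B+tD$. Given a decomposition $\beta=\beta_1+\beta_2$ with $D\cdot\beta_1\neq0$, we say that $t$ is \emph{critical for $\beta_1$} if $B_t\cdot\beta_1\in\Z$. The stack $\fM_\beta^{B_t}$ is constant on every interval without critical values.

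By induction, a product of $r\geq2$ factors in Proposition \ref{prop:wc} has only components of degree at least $r-k$. We write $\equiv$ for equality modulo components of degree at least $3-k$. For rational $t$ and small rational $\epsilon>0$, the proposition gives
\begin{equation}\label{eq:jump}
\delta_\beta^{B_t}\equiv\delta_\beta^{B_{t\pm\epsilon}}+\sum_{\substack{t\text{ critical for }\beta_1\\ \pm D\cdot\beta_1>0}}\sW_{\beta_1}\sW_{\beta_2}.
\end{equation}
The interval $(0,1]$ contains exactly $|D\cdot\beta_1|$ values which are critical for $\beta_1$. We subtract the two equations \eqref{eq:jump}, sum over the critical values in $(0,1]$, and use \eqref{eq:twist}. This gives
\begin{equation}\label{eq:period}
\big(e^{-\ad\sd_D}-1\big)\delta_\beta^{B_\epsilon}=\delta_\beta^{B_{1+\epsilon}}-\delta_\beta^{B_\epsilon}\equiv-\sum_{\beta_1+\beta_2=\beta}(D\cdot\beta_1)\,\sW_{\beta_1}\sW_{\beta_2}.
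\end{equation}
The right-hand side has degree $2-k$.

Suppose that the lowest component of $\delta^{B_\epsilon}_\beta$ on some $\cF_n$ has degree $j<1-k$. The part of \eqref{eq:period} of degree $j+1$ shows that this component commutes with $\sd_D$. Since $j<0$, this contradicts Lemma \ref{lem:lef}. By \eqref{eq:jump} for $t=0$, the operators $\delta^B_\beta$ and $\delta_\beta^{B_\epsilon}$ agree in degrees at most $1-k$. This proves (1), and the part of \eqref{eq:period} of degree $2-k$ is \eqref{eq:recW}.

It remains to prove (2). If $k\geq2$, then by Lemma \ref{lem:lef}, $\sW_\beta$ is the unique solution of degree $1-k$ of \eqref{eq:recW}. This linear system is independent of $B$ and defined over $\C(y^{1/2})$, so the same holds for $\sW_\beta$. If $k=1$, the coefficients are rational by Lemma \ref{lem:fine}. Independence of $B$ follows from \eqref{eq:base} for a $(-1)$-curve. For $\beta=-K_S$, the bundle $L$ is trivial, so \eqref{eq:twist} holds for all divisors. It changes $B\cdot\beta$ by an arbitrary integer and preserves the lowest component.
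\end{proof}

\section{Proof of Theorem \ref{thm:corr}}\label{sec:corr}
We prove the theorem for $I^B_\beta$, where $B$ is any class generic for $\beta$.

The coefficients in $z$ of $I_\beta^B(a;\gamma)$ are polynomials in $a$, and by (b) so are those of $F_\beta(a;\gamma)$. Both series satisfy the divisor equation: an insertion $(0,D)$ multiplies them by $D\cdot\beta$. So we can assume that $n\geq2$, and then, by Zariski density, that all the $a_i$ are nonzero. When $K_S^2\leq6$, part (2) now follows from Lemma \ref{lem:fine} and Proposition \ref{prop:lead}(1). Comparing \eqref{eq:E} with \eqref{eq:delta0}, we see that part (1) is equivalent to
\begin{equation}\label{eq:goal}
\sE_\beta=-z^{-k}\,\sW_\beta .
\end{equation}
By \eqref{eq:recW}, the operators $-z^{-k_\beta}\sW_\beta$ satisfy \eqref{eq:rec} whenever $D^2\neq0$.

\medskip
Case I: $2\leq K_S^2\leq6$. The classes with $k=1$ are $(-1)$-curves, and for them \eqref{eq:goal} is \eqref{eq:base}. For $k\geq2$, equation \eqref{eq:goal} follows by induction on $k$ from the common recursion and Lemma \ref{lem:lef}.

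\medskip
Case II: $K_S^2\geq7$. We blow up general points until we reach a del Pezzo surface of degree $6$, and pull back $\beta$, $L$ and the $\gamma_i$. By Lemmas \ref{lem:GWbl} and \ref{lem:shbl}, neither side changes. So both parts follow from Case I.

\medskip
Case III: $K_S^2=1$ and $L=\cO$. The induction of Case I applies once we know \eqref{eq:goal} for $\beta_0=-K_S$. Put $\Delta=\sE_{\beta_0}+z^{-1}\sW_{\beta_0}$.

Let $\pi:S\to S'$ contract a $(-1)$-curve $e$, and let $\beta=\beta_0+e=-\pi^*K_{S'}$. By Case I for $S'$ and Lemmas \ref{lem:GWbl} and \ref{lem:shbl}, equation \eqref{eq:goal} holds for $\beta$. Since $k_\beta=2$, every decomposition of $\beta$ other than $\beta_0+e$ consists of two $(-1)$-curves. Comparing the two recursions for $\beta$ with $D=e$, we get
\[
[\Delta,\sE_e]=0 .
\]

Suppose that $\Delta\neq0$. Let $P(a;\gamma)$ be the coefficient in $F_{\beta_0}(a;\gamma)-I^B_{\beta_0}(a;\gamma)$ of the lowest power of $z$ which occurs for some $(a,\gamma)$ with $\sum(\deg\gamma_i-1)=0$. We set $P=0$ for the other degrees. Then $P$ is nonzero, polynomial in $a$, and satisfies the divisor equation. The lowest order in $z$ of a normally ordered coefficient of $[\Delta,\sE_e]$ comes from single contractions of $P$ with the genus $0$ part of $\sE_e$. By Lemma \ref{lem:exc}, we obtain
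\begin{equation}\label{eq:poisson}
\sum_{\emptyset\neq J\subset\{1,\dots,n\}}a_J\,\Big(\prod_{i\in J}\int_e\gamma_i\Big)\,P\big((a_i,\gamma_i)_{i\notin J},(a_J,e)\big)=0,\qquad a_J=\sum_{i\in J}a_i,
\end{equation}
identically on the hyperplane $\sum a_i=0$.

Take $\gamma_1=\dots=\gamma_m=e$ with $1\leq m<n$, and the other $\gamma_i$ in $\pi^*H^*(S')$. The subsets $J$ with one element contribute $-(a_1+\dots+a_m)P(a;\gamma)$ to \eqref{eq:poisson}. The other terms involve $P$ with at least one and fewer than $m$ insertions $e$. Since $a_1+\dots+a_m$ is a nonzero linear form on the hyperplane, induction on $m$ gives $P(a;\gamma)=0$.

Thus $P$ vanishes on all lists which contain both the class $e$ and a class pulled back from $S'$. Any list can be brought to this form by adding $(0,e)$ and $(0,\beta)$, which multiplies $P$ by $(e\cdot\beta_0)(\beta\cdot\beta_0)=2$. So $P=0$, a contradiction. \qed

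\section{Elliptic genera and Fano threefolds}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
We take $L=\cO$. For an operator $A$ on $\cF$, put $\langle A\rangle_q=\Tr(q^{\mathsf N}A)/\Tr(q^{\mathsf N})$, where $\mathsf N$ is the energy. Only the part of $A$ of energy $0$ and degree $0$ contributes.

Degenerate $E$ to a cycle of two rational curves. By the degeneration formula and \eqref{eq:tube}, the disconnected series of $S\times E$ with the insertions $e^{s(\pt\times1)}$ is $\Tr(q^{\mathsf N})$. With one more insertion $D\times\omega$, it is $\Tr\big(q^{\mathsf N}\sZ(DS_0,e^{s\xi})\big)$. The connected series is the quotient of these two. By \eqref{eq:rigid} and the divisor equation,
\[
F_\beta^{S\times E}=-z^k\sum_{g,d}N_{g,\beta,d}\,h^{2g-2}q^d=-z^k\big\langle\sE_\beta(\underbrace{\pt,\dots,\pt}_{k-1})\big\rangle_q .
\]

Let $U_m$ be the part of energy $0$ of
\[
\frac1{2\sinh(z/2)}\int_{M_\beta}H^m\,X(M_\beta)\ch V(\FF).
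\]
Since $H=\tau_0(\pt)$, the operator $U_m$ is described as in Lemma \ref{lem:fine}, with $m$ more insertions $(0,\pt)$ in \eqref{eq:delta0}. By Theorem \ref{thm:corr}, it has no component of degree $<m+1-k$, and its component of degree $m+1-k$ is $-z^k\sE_\beta(\pt,\dots,\pt)$. Hence
\[
\langle U_{k-1}\rangle_q=F_\beta^{S\times E},\qquad\langle U_m\rangle_q=0\quad\text{for }m\geq k .
\]

It remains to compute $\langle U_m\rangle_q$. Wick's formula reads
\[
\big\langle e^{\alpha_{-r}(\gamma)}e^{\alpha_r(\gamma')}\big\rangle_q=\exp\Big(\frac{rq^r}{1-q^r}\int_S\gamma\gamma'\Big).
\]
With \eqref{eq:kernel}, it gives
\[
\langle V(\FF)\rangle_q=\exp\sum_{r>0}\frac{q^r}{r(1-q^r)}\Big((1-y^r)\psi^r\TT^\vee+(1-y^{-r})\psi^r\TT\Big).
\]
The Chern character of the right-hand side is the multiplicative class of $\TT=T_{M_\beta}-\cO$ given by the series
\[
\prod_{n\geq1}\frac{(1-q^ne^{x+z})(1-q^ne^{-x-z})}{(1-q^ne^x)(1-q^ne^{-x})}.
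\]
The Chern roots of $T_{M_\beta}$ turn $X(M_\beta)$ into $\Ell(M_\beta)$, and the summand $-\cO$ turns $1/(2\sinh(z/2))$ into $1/\vartheta(z)$. So $\langle U_m\rangle_q=\vartheta(z)^{-1}\int H^m\Ell(M_\beta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jac}]
We have $\ch_1(\FF)=\beta+H$, so Grothendieck--Riemann--Roch for $\TT$ gives $c_1(M_\beta)=kH$. With $q=e^{2\pi i\tau}$, the function $\vartheta$ changes sign under $x\mapsto x+2\pi i$, and
\[
\vartheta(x+2\pi i\tau)=-q^{-1/2}e^{-x}\vartheta(x),\qquad\vartheta(x/\tau,-1/\tau)=\tau^{-1}e^{x^2/4\pi i\tau}\vartheta(x,\tau).
\]
Hence $\int H^{k-1}\Ell(M_\beta)$ transforms as a Jacobi form of weight $1-k$ and index $(\beta^2+1)/2$, except that the integrand acquires the exponential of a multiple of $c_1(M_\beta)$. By the vanishing in Theorem \ref{thm:ell}, this exponential has no effect.

The part of $\Ell(M_\beta)$ of lowest total degree in $z$ and the $x_i$ is $\prod(x_i+z)$, and $\dim M_\beta=2g_\beta+k-1$. So
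\[
\int H^{k-1}\Ell(M_\beta)=z^{k-1}\int H^{k-1}c_{2g_\beta}(T_{M_\beta})+O(z^k).
\]
The quotient by $\vartheta(z)^{k-1}$ is therefore holomorphic, has weight $0$ and index $g_\beta$, and has the stated value at $z=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
In both cases $L$ is nef. We first compute the connected invariants of $Y$ relative to $S_\infty$ alone, without interior insertions. Consider a class over $\beta$ which has intersection number $n_0$ with $S_0$, and let $\ell$ be the number of relative markings. Then $\ell\leq n_0-L\cdot\beta\leq n_0$. The virtual dimension is $k_\beta+n_0+\ell$, and the relative insertions have degree at most $2\ell$. So a nonzero invariant has $\beta=0$, $\ell=n_0$, and a point class at each relative marking. The curve lies in a fiber, so $\ell=1$. The invariant is $1$ in genus $0$, and it vanishes in higher genus because $\lambda_g^2=0$. Thus this pair defines the vector $\exp(h^{-1}\alpha_{-1}(1))|0\rangle$.

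For (2), degenerate $\PP^1$ to a chain of $n+2$ rational curves, with one insertion on each inner component. By Section \ref{subsec:tube}, the inner components contribute the operators $\sG_{\gamma_i}$. The two ends contribute the vector above and its transpose.

For (1), degenerate $\PP^3$ repeatedly to the normal cone of a plane. We obtain $\PP^3$ followed by a chain of $2d+1$ copies of $Y$, and we put one point in each copy except the last. These copies contribute $\sG_\pt^{2d}$, and the last one contributes the vector above. For $\PP^3$ relative to the plane in degree $d'>0$, the virtual dimension is $3d'+\ell>2\ell$. So this component contributes $\langle0|$.
\end{proof}

\section{Numerical results}\label{sec:num}

Case I: a $(-1)$-curve $e$. Here $M_e$ is a point, so $F_e^{S\times E}=1/\vartheta(z)$. For example, $N_{1,e,1}=-1$. This is the contribution of the curves $e\cup E_x$ for $x\in e$, whose obstruction bundle is the normal bundle of $e$.

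\medskip
Case II: plane cubics. Weak Jacobi forms of weight $0$ and index $1$ form a one-dimensional space, and there are $12$ rational cubics through $8$ points. By Corollary \ref{cor:jac},
\[
\vartheta(z)^{-7}F_{3}^{\PP^2\times E}=(y+10+y^{-1})+(10y^2-64y+108-64y^{-1}+10y^{-2})\,q+\cdots .
\]
The constant term in $q$ is the Block--G\"ottsche polynomial. The coefficient of $z^9q$ in $F_3^{\PP^2\times E}$ gives $N_{1,3,1}=108$. This agrees with the value $12\beta^2$ found by degenerating $E$ directly.

\medskip
Case III: $\PP^3$ in low degree. Let $l$ be the class of a line in $\PP^2$ and $\varphi(\gamma)=\sum_{a\neq0}h\,\cS(az)\alpha_a(\gamma)$. For $d=1,2$ we have $M_{dl}=\PP^{3d-1}$, and $\tau_a(\pt)$ is divisible by $H$. By Theorem \ref{thm:corr}, $\sE_{dl}(\pt)$ is the part of energy $-d$ of
\[
h^{-2}\,\cS(z)^{3d-2}\nord{\frac{\varphi(1)^{3d-2}}{(3d-2)!}\,e^{d\varphi(l)}}.
\]
In degrees $1$, $2$ and $3$, the series of Corollary \ref{cor:fano}(1) are then
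\[
h^{-2}\cS(z)^2,\qquad3h^{-4}\cS(z)^4,\qquad15h^{-6}\cS(z)^6+h^{-2}\cS(z)^{10}.
\]
A smooth rational curve of degree $d$ contributes $h^{-2}\cS(z)^{4d-2}$ to the connected series. So we recover one line through two points, no conic through four points, and one twisted cubic through six points, and all the BPS invariants of higher genus vanish in these three cases.

\end{document}
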